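\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Exp}{\mathbb{E}}
\newcommand{\Search}{\mathrm{Search}}
\newcommand{\Rand}{\mathrm{R}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ZO}{\{0,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Finding a Falsified Clause in Random CNFs is Hard for Communication
Already at Constant Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every large enough constant $\Delta$, two players need
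$\Omega(n)$ bits of deterministic communication to find a falsified clause of
a random $\Delta$-CNF with $n$ variables and $8\cdot 2^{\Delta}n$ clauses. More
generally, at every larger width and under every balanced partition of the
variables, the randomized cost with error $\eps$ is
$\min\{n,2^{\Theta(\Delta)}\log(1/\eps)\}$ up to a constant factor. Linear lower
bounds were previously known only for $\Delta=\Omega(\log n)$. We also obtain a
$2^{\Omega(n)}$ size lower bound for tree-like Cutting Planes refutations of
random CNFs of constant width.
\end{abstract}

\section{Introduction}

The subject of this paper is the following two-party problem.

\begin{definition}[\cite{LNNW95}]
Let $\varphi=C_1\wedge\dots\wedge C_m$ be an unsatisfiable CNF whose variables
are partitioned as $X\sqcup Y$. The \emph{falsified clause search problem}
$\Search_\varphi$ is:
\begin{itemize}[itemsep=0pt,topsep=2pt,leftmargin=2.5cm]
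\item[\textit{input:}] Alice holds $x\in\ZO^X$ and Bob holds $y\in\ZO^Y$;
\item[\textit{output:}] an index $i$ with $C_i(x,y)=0$.
\end{itemize}
\end{definition}

Lower bounds for this problem have two standard uses, and the width of
$\varphi$ matters for both.

\paragraph{Proof complexity.}
A short tree-like refutation of $\varphi$ gives a cheap protocol for
$\Search_\varphi$, provided that its lines are cheap to evaluate. This is the
usual route to lower bounds for tree-like Cutting Planes
\cite{IPU94,HN12,GP18}. Random formulas of constant width are a standard
candidate for being hard in every proof system, but they have been out of reach
of this route.

\paragraph{Circuit complexity.}
$\Search_\varphi$ reduces to the monotone Karchmer--Wigderson game \cite{KW90}
of a function with one input bit per clause \cite{HP17,FPPR22}. A deterministic
$\Omega(n)$ lower bound for a formula with $m=O(n)$ clauses therefore gives a
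monotone formula size bound of $2^{\Omega(m)}$. Bounds of this strength were
first proved by Pitassi and Robere \cite{PR17}, for specially constructed
formulas. A random CNF can be unsatisfiable with $O(n)$ clauses only if its
width is constant.

\subsection{Random CNF}

\begin{definition}
A formula $\bm\varphi\sim\mathfrak F(m,n,\Delta)$ consists of $m$ independent
clauses over $n$ variables. Each clause has a uniformly random set of $\Delta$
variables and uniformly random signs.
\end{definition}

If $m\ge 2^\Delta n$, a union bound over assignments shows that $\bm\varphi$ is
unsatisfiable with high probability (whp). Riazanov, Sofronova, Sokolov and Yuan
proved the following.

\begin{theorem}[\cite{RSSY25}]\label{th:rssy}
Let $\Delta\ge C\log n$ for a large enough constant $C$, and let
$m=O(2^\Delta n)$. For $\bm\varphi\sim\mathfrak F(m,n,\Delta)$ and a uniformly
random partition of the variables, whp the bounded-error randomized
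communication complexity of $\Search_{\bm\varphi}$ is $\Omega(n)$.
\end{theorem}

We remove the assumption of logarithmic width and obtain a trade-off between
width, error and communication. Call a partition $[n]=X\sqcup Y$
\emph{balanced} if $|X|,|Y|\ge n/3$. Write $\Rand_\eps$ for public-coin
communication complexity with error $\eps$. Our main theorem is as follows.

\begin{theorem}\label{th:main}
There are absolute constants $c>0$ and $\Delta_0$ with the following property.
Let $\Delta_0\le\Delta\le n$ and $m\le 2^{1.01\Delta}n$. Then whp over
$\bm\varphi\sim\mathfrak F(m,n,\Delta)$, for every balanced partition of the
variables:
\begin{enumerate}
\item\label{it:dist} Every deterministic protocol of cost at most $cn$ fails to
output a falsified clause on at least an $\exp(-2^{-c\Delta}n)$ fraction of the
inputs. In particular, the deterministic complexity of $\Search_{\bm\varphi}$ is
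$\Omega(n)$.
\item\label{it:rand} For every $0<\eps\le 1/3$,
\[
\Rand_\eps(\Search_{\bm\varphi})=
\Omega\bigl(\min\{n,\ 2^{c\Delta}\log(1/\eps)\}\bigr).
\]
\end{enumerate}
The hidden constants are absolute.
\end{theorem}

Theorem~\ref{th:rssy} is the case $\Delta\ge c^{-1}\log n$, $\eps=1/3$, since a
random partition is balanced whp. In that range the new statement also covers
all balanced partitions at once, and more clauses. At constant width it gives a
linear bound for deterministic protocols, and even for error $2^{-\Omega(n)}$.

The trade-off is optimal up to the value of $c$, because of a simple sampling
protocol.

\begin{proposition}\label{pr:upper}
If $m\ge 8\cdot 2^\Delta n$, then whp over
$\bm\varphi\sim\mathfrak F(m,n,\Delta)$, for every partition and every
$0<\eps\le1/3$ we have
$\Rand_\eps(\Search_{\bm\varphi})=O(\min\{n,\ 2^{\Delta}\log(1/\eps)\})$.
\end{proposition}

At constant width and constant error the problem thus costs $O(1)$ bits. So the
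usual simulation of tree-like Cutting Planes by bounded-error protocols gives
nothing for these formulas. Our method applies to that proof system directly.

\begin{theorem}\label{th:cp}
Let $\Delta_0\le\Delta\le n$ and $2^\Delta n\le m\le 2^{1.01\Delta}n$. Then whp
$\bm\varphi\sim\mathfrak F(m,n,\Delta)$ is unsatisfiable and every tree-like
semantic Cutting Planes refutation of it has $2^{\Omega(n)}$ lines.
\end{theorem}

There is no restriction on the coefficients in Theorem~\ref{th:cp}. The constant
$\Delta_0$ is large, so random $3$-CNFs are not covered. We also do not address
dag-like refutations.

\subsection{Prior Results and Technique}

The closest earlier work is \cite{RSSY25}. It converts a protocol into a
subcube-like one and follows the closure of the fixed variables in an expander.
This bounds the success probability of a cost-$d$ protocol by
$d\cdot 2^{-\Omega(\Delta)}+\exp(-d)$, which for linear $d$ is informative only
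at logarithmic width. That width is used a second time to discard the clauses
that lie mostly on one side of the partition.

The exponential lower bounds for dag-like Cutting Planes on random CNFs
\cite{HP17,FPPR22,Sok24} also need logarithmic width. At constant width, lower
bounds are known for the \emph{depth} of semantic Cutting Planes \cite{FGI21}.
Communication lower bounds at constant width are known for formulas composed
with a gadget \cite{HN12,GP18,PR17}, but a random formula has no such structure.
Recent average-case bounds for communication and for tree-like semantic proofs
\cite{dREGJR26,dREGR26} concern clique formulas, and \cite{dREGJR26} points out
the analogous sampling obstacle there. We know of no earlier linear
communication bound, and no superpolynomial tree-like Cutting Planes size bound,
for random CNFs of constant width.

We construct a signed measure of total mass $1$ that is exponentially small on
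every rectangle falsifying a fixed clause. This is a form of the generalized
discrepancy method, and our use of orthogonality is modelled on
\cite{She11,SZ09}. Truncated signed densities are familiar from
pseudo-calibration \cite{BHK19} and from the pseudo-measure of \cite{dRPR23}.
The proof has four steps.
\begin{enumerate}
\item We replace the event ``this part of the clause is false'' by the
parity checks of a linear code of large distance. By expansion, the resulting
tests are \emph{exactly} $r$-wise independent for $r=\Omega(n/\Delta)$.
Unique neighbours play the same role in sum-of-squares lower bounds
\cite{Gri01,KMOW17}.
\item The measure is the inclusion--exclusion formula for ``no test fires'',
truncated at level $D=\Theta(r)$. Where a given clause is false, everything
cancels except level $D$. That level has spectral norm
$2^{-\Omega(\Delta D)}=2^{-\Omega(n)}$.
\item To allow errors, we bound the measure of an \emph{arbitrary} rectangle in
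terms of its uniform measure. We combine a density-restoring partition
\cite{GLMWZ16,GPW20} of Alice's set with a level-$k$ inequality for its parts.
Level-$k$ inequalities for pseudorandom sets appear in \cite{KLM23}, and a
similar two-stage scheme is used for streaming lower bounds in \cite{FMW26}.
\item As in \cite{HP17,FPPR22,Sok24,RSSY25}, unevenly split clauses are treated
separately. At constant width a random assignment falsifies linearly many of
them, so we do not discard them. They get a second, shorter
inclusion--exclusion sum.
\end{enumerate}

\section{Notation and Tools}

Logarithms are binary, and $\Ent$ is the binary entropy function. ``Whp'' means
with probability $1-o(1)$ as $n\to\infty$. The output of a protocol is the label
of the leaf that it reaches. Unless stated otherwise, probabilities and
expectations are over a uniform assignment. A \emph{rectangle} is a set
$A\times B\subseteq\ZO^X\times\ZO^Y$. The set $F_i$ of assignments falsifying
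$C_i$ is a rectangle. For a family $(f_i)$ we write $f_S=\prod_{i\in S}f_i$.

Throughout, $\Delta\ge\Delta_0$, where the absolute constant $\Delta_0$ is large
enough for all the numerical estimates below. Since $n\ge\Delta$, this makes $n$
large too. We fix a constant $0<\eta\le1/1000$ with $\Ent(2\eta)\le 1/1000$.

Let $N(i)$ be the set of variables of $C_i$, and let
$N(S)=\bigcup_{i\in S}N(i)$.

\begin{definition}
A $\Delta$-CNF is \emph{$r$-expanding} if $|N(S)|\ge(1-\eta)\Delta|S|$ for all
$S\subseteq[m]$ with $|S|\le r$.

Given a partition $[n]=P\sqcup Q\sqcup Y$, a clause is \emph{regular} if it has
at least $\Delta/14$ variables in each of the three parts. A partition $(X,Y)$
is \emph{good} for $\varphi$ if for some split $X=P\sqcup Q$ at most
$6\cdot2^{0.99\Delta}n$ clauses are irregular.
\end{definition}

The next lemma contains all that the lower bounds need from the randomness of
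the formula. It is a routine union bound, proved in Appendix~\ref{app:random}.

\begin{lemma}\label{lm:random}
There is an absolute constant $0<\kappa<1/2$ such that for
$m\le2^{1.01\Delta}n$, whp $\bm\varphi\sim\mathfrak F(m,n,\Delta)$ is
$\lfloor\kappa n/\Delta\rfloor$-expanding and every balanced partition is good
for it.
\end{lemma}

We need the classical level-$k$ inequality in a version for bounded
independence. It is proved in Appendix~\ref{app:level}.

\begin{lemma}\label{lm:level}
Let $(\xi_i)_{i\in I}$ be $r$-wise independent random variables with mean zero
and values in $[-1,1]$. Let $k\ge1$, and let $t\ge2$ be an even integer with
$tk\le r$. If $E$ is an event and $|f|\le\one_E$, then
\[
\sum_{S\subseteq I,\ |S|=k}\Exp[f\xi_S]^2\le t^k\Pr[E]^{2-2/t}.
\]
\end{lemma}

The last tool is used only for Theorem~\ref{th:cp}. A \emph{triangle} is a set
$\{(x,y):u(x)\ge v(y)\}$, where $u,v$ are real functions. The complement of a
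triangle is a triangle. In Appendix~\ref{app:triangles} we derive the following
from theorems of Grothendieck and Macaev.

\begin{lemma}\label{lm:triangles}
For every $1<p<\infty$ there is a constant $M_p\ge1$ with the following
property. Let $G$ be a real matrix with at most $2^n$ rows, whose sum over every
rectangle is at most $\beta$ in absolute value. Then its sum over any
intersection of at most $d$ triangles is at most $8M_p^d\,2^{n/p}\beta$ in
absolute value.
\end{lemma}

\section{Refuting Expanding CNFs}

Both lower bounds follow from one statement about expanding formulas.

\begin{theorem}\label{th:witness}
There is an absolute constant $0<\delta<1$ with the following property. Let
$\varphi$ be a $\lfloor\kappa n/\Delta\rfloor$-expanding $\Delta$-CNF with $n$
variables and $m\le2^{1.01\Delta}n$ clauses, and let $(X,Y)$ be good for
$\varphi$. Then there are real functions $\nu$ and $W\ge0$ on
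$\ZO^X\times\ZO^Y$ such that:
\begin{enumerate}[label=\textup{(W\arabic*)},leftmargin=1.5cm]
\item\label{w1} $\Exp[\nu]=1$;
\item\label{w2} $|\Exp[\nu\one_R]|\le2^{-\delta n}$ for every rectangle $R$
contained in some $F_i$;
\item\label{w3} $|\Exp[\nu\one_R]|\le\Exp[W\one_R]+2^{-\delta n}$ for every
rectangle $R$;
\item\label{w4} $\Exp[W^2]\le\exp(2^{-\delta\Delta}n)$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:derive} deduces the results stated in the introduction.
Section~\ref{sec:tests} defines the tests and a signed measure for the regular
clauses. Sections~\ref{sec:density} and~\ref{sec:arbitrary} bound this measure
on arbitrary rectangles. Section~\ref{sec:final} adds the irregular clauses and
proves Theorem~\ref{th:witness}.

\subsection{Deriving Theorems~\ref{th:main} and~\ref{th:cp} from
Theorem~\ref{th:witness}}\label{sec:derive}

Fix a formula satisfying the conclusion of Lemma~\ref{lm:random} and any
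balanced partition. Let $\nu$ and $W$ be given by Theorem~\ref{th:witness}.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Put $c=\delta/4$. Consider a deterministic protocol of cost $d\le cn$, and let
$\Err$ be the set of inputs on which it fails. A leaf rectangle labelled $i$
splits into its intersection with $F_i$ and at most two rectangles disjoint from
$F_i$. This partitions the inputs into at most $3\cdot2^d$ rectangles, and those
of the second kind partition $\Err$. Apply \ref{w2} to the first kind and
\ref{w3} to the second. By \ref{w1} and Cauchy--Schwarz,
\[
1\le\Exp[W\one_{\Err}]+3\cdot2^{d-\delta n}
\le\sqrt{\Exp[W^2]\Pr[\Err]}+2^{-\delta n/2}.
\]
Now \ref{w4} and $n\ge\Delta\ge\Delta_0$ give
\[
\Pr[\Err]\ge(1-2^{-\delta n/2})^2\exp(-2^{-\delta\Delta}n)
\ge\exp\bigl(-4\cdot2^{-\delta n/2}-2^{-\delta\Delta}n\bigr)
\ge\exp(-2^{-c\Delta}n).
\]
This proves item~\ref{it:dist}.

For item~\ref{it:rand}, take a public-coin protocol of cost $d$ and error
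$\eps$. Run it independently $j=\lfloor 2^{-c\Delta}n/\ln(1/\eps)\rfloor+1$
times, check each answer with two bits, and output a correct answer if there is
one. The error is at most $\eps^j<\exp(-2^{-c\Delta}n)$. Some fixing of the
coins achieves this error on the uniform distribution, so item~\ref{it:dist}
gives $j(d+2)>cn$. Hence
\[
d+2>\frac c2\min\{n,\ 2^{c\Delta}\ln(1/\eps)\}.
\]
The right-hand side is at least $4$, so $d$ is at least half of it.
\end{proof}

A \emph{semantic Cutting Planes} refutation is a sequence of linear inequalities
in the variables of $\varphi$ that ends with $0\ge1$. Each line either expresses
a clause or is implied over $\ZO^n$ by at most two earlier lines. The refutation
is \emph{tree-like} if each line is used as a premise at most once.

\begin{proof}[Proof of Theorem~\ref{th:cp}]
The expected number of satisfying assignments is at most $2^ne^{-n}$, which
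gives unsatisfiability. A tree-like refutation with $s$ lines yields a decision
tree of depth $d=O(\log s)$ that queries the truth values of lines and always
finds a falsified clause \cite{IPU94}. (Maintain a subtree with a false root,
and query a line that splits it in ratio between $1:2$ and $2:1$.)

A linear inequality defines a triangle. So the inputs reaching a leaf labelled
$i$ form an intersection $\Lambda\subseteq F_i$ of at most $d$ triangles. By
\ref{w2}, the matrix $2^{-n}\nu\one_{F_i}$ satisfies the hypothesis of
Lemma~\ref{lm:triangles} with $\beta=2^{-\delta n}$. Take $p=2/\delta$ and sum
over the leaves:
\[
1=\sum_\Lambda\Exp[\nu\one_\Lambda]\le 8\,(2M_p)^d\,2^{-\delta n/2}.
\]
Since $M_p$ is an absolute constant, $d=\Omega(n)$.
\end{proof}

For completeness we also give the matching protocol.

\begin{proof}[Proof of Proposition~\ref{pr:upper}]
The number of clauses falsified by a fixed assignment is binomial with mean
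$2^{-\Delta}m\ge8n$. It is below half its mean with probability at most
$e^{-n}$. So whp every assignment falsifies at least a $2^{-\Delta-1}$ fraction
of the clauses. The players publicly sample
$\lceil2^{\Delta+1}\ln(1/\eps)\rceil$ clauses. Alice reports which of them she
satisfies, and Bob names a falsified sample if there is one. This fails with
probability at most $\eps$. Alternatively, they exchange their inputs using $n$
bits.
\end{proof}

\subsection{Local Tests and Inclusion--Exclusion}\label{sec:tests}

From now on $\varphi$ and $(X,Y)$ are as in Theorem~\ref{th:witness}, and
$X=P\sqcup Q$ is a split showing that the partition is good. Let $I$ and $J$
index the regular and the irregular clauses, respectively. Set
\[
r=\lfloor\kappa n/\Delta\rfloor,\qquad D=\lfloor r/16\rfloor,\qquad
q=2^{-\Delta/16}.
\]
We assume $r\ge16000$. The remaining case is easy and is handled in
Section~\ref{sec:final}.

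Let $V\subseteq N(i)$ with $|V|\ge\Delta/14$. Choose a subspace
$\Gamma\subseteq\mathbb F_2^V$ that is maximal subject to all its nonzero
vectors having weight greater than $2\eta\Delta$. By maximality, every vector of
$\mathbb F_2^V$ is within distance $2\eta\Delta$ of $\Gamma$. This gives the
Gilbert--Varshamov bound
\[
|\Gamma|\ge2^{|V|-\Ent(2\eta)\Delta}\ge2^{|V|-\Delta/1000}\ge 1/q+1.
\]
Let $e\in\mathbb F_2^V$ falsify all literals of $C_i$ on $V$. The \emph{test for
$C_i$ on $V$} is the following function of an assignment $w$:
\[
\psi(w)=\frac1{|\Gamma|-1}\sum_{U\in\Gamma\setminus\{0\}}
(-1)^{\langle U,\,w_V-e\rangle}
=\begin{cases}
1&\text{if }w_V-e\in\Gamma^\perp,\\
-1/(|\Gamma|-1)&\text{otherwise.}
\end{cases}
\]
A test takes two values, namely $1$ and a value in $[-q,0)$. It equals $1$ on
$F_i$, and
\begin{equation}\label{eq:moments}
\Exp[\psi]=0,\qquad\Exp[\psi^2]=\frac1{|\Gamma|-1}\le q,\qquad
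\Exp|\psi|=\frac2{|\Gamma|}.
\end{equation}

We attach a function $h_i$ to each clause.
\begin{itemize}
\item For $i\in I$, let $a_i$ be the test for $C_i$ on $N(i)\cap P$, and let
$b_i$ be the test on $N(i)\cap Y$. Let $g_i\in\ZO$ indicate that all literals of
$C_i$ on $Q$ are false. Put $h_i=g_ia_ib_i$.
\item For $i\in J$, let $h_i$ be the test for $C_i$ on all of $N(i)$.
\end{itemize}
In both cases $|h_i|\le1$, the function $h_i$ depends only on the variables in
$N(i)$, and $h_i=1$ on $F_i$.

\begin{lemma}\label{lm:indep}
Let $S\subseteq[m]$ with $1\le|S|\le r$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{i:mean} $\Exp[h_S]=0$.
\item\label{i:indep} If one test is chosen for each clause in $S$, then these
tests are mutually independent.
\item\label{i:gate} If $S\subseteq I$, then $\Exp[g_S]\le q^{|S|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
At least $2|N(S)|-\Delta|S|\ge(1-2\eta)\Delta|S|$ variables occur in exactly one
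clause of $S$. Hence some $i\in S$ shares at most $2\eta\Delta$ variables with
the other clauses of $S$. It follows that every nonzero codeword of a test for
$C_i$ involves a variable that occurs in no other clause of $S$.

For \ref{i:mean}, expand into characters the test $a_i$ (if $i\in I$) or $h_i$
(if $i\in J$). Each character involves a variable on which no other factor of
$h_S$ depends. Here we use that $g_i$ and $b_i$ do not depend on $P$. So every
term has mean zero.

For \ref{i:indep}, view the codes $\Gamma_j$ of the chosen tests as subspaces of
$\mathbb F_2^n$. Suppose $\sum_{j\in S}U_j=0$ with $U_j\in\Gamma_j$ not all
zero. The first paragraph, applied to $\{j:U_j\ne0\}$, gives a variable that
appears in exactly one $U_j$, a contradiction. So the sum of the $\Gamma_j$ is
direct. Each test is a function of the linear forms in its own code, so the
tests are independent.

For \ref{i:gate}, note that
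\[
|N(S)\cap Q|\ge\sum_{j\in S}|N(j)\cap Q|-\bigl(\Delta|S|-|N(S)|\bigr)
\ge(1/14-\eta)\Delta|S|\ge\Delta|S|/16.
\]
At most one assignment to these variables makes $g_S=1$.
\end{proof}

Thus each of the families $(a_i)_{i\in I}$, $(b_i)_{i\in I}$ and
$(h_i)_{i\in J}$ is $r$-wise independent. The signed measure for the regular
clauses has density
\[
\mu=\sum_{S\subseteq I,\ |S|\le D}(-1)^{|S|}h_S .
\]
Pairing $S$ with $S\cup\{i\}$ gives the following identity.

\begin{fact}\label{fc:cancel}
Let $i\in Z\subseteq[m]$ and $\ell\ge1$. On $F_i$,
\[
\sum_{S\subseteq Z,\ |S|\le\ell}(-1)^{|S|}h_S
=(-1)^\ell\sum_{S\subseteq Z\setminus\{i\},\ |S|=\ell}h_S .
\]
\end{fact}

\begin{lemma}\label{lm:spectral}
Every rectangle $R$ satisfies $|\Exp[\mu\one_R]|\le\sqrt{\Pr[R]}$. If
$R\subseteq F_i$ for some $i\in I$, then $|\Exp[\mu\one_R]|\le q^D$.
\end{lemma}

\begin{proof}
Let $S\ne S'$ be subsets of $I$ of size at most $D$, so that
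$|S\cup S'|\le r$. The $g_i$ depend only on $Q$ and the $a_i$ only on $P$.
Hence Lemma~\ref{lm:indep}\ref{i:indep} and \eqref{eq:moments} give
\[
\Exp[g_Sa_S\,g_{S'}a_{S'}]=\Exp[g_Sg_{S'}]\Exp[a_Sa_{S'}]=0,\qquad
\Exp[(g_Sa_S)^2]\le q^{|S|}.
\]
Likewise the functions $b_S$ are orthogonal, with $\Exp[b_S^2]\le q^{|S|}$.

Let $R=A\times B$ and $0\le k\le D$. By Cauchy--Schwarz and Bessel's inequality,
\[
\sum_{S\subseteq I,\ k\le|S|\le D}|\Exp[h_S\one_R]|
=\sum_{S\subseteq I,\ k\le|S|\le D}
|\Exp[\one_Ag_Sa_S]|\,|\Exp[\one_Bb_S]|
\le q^k\sqrt{\Pr[A]\Pr[B]}.
\]
The first claim is the case $k=0$. The second follows from the case $k=D$ and
Fact~\ref{fc:cancel}.
\end{proof}

If all clauses were regular, Lemma~\ref{lm:spectral} and $\Exp[\mu]=1$ would
already show that an errorless protocol has at least $q^{-D}=2^{\Omega(n)}$
leaves. The rest of the proof deals with errors and with irregular clauses.

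\subsection{Density Restoring for Clauses}\label{sec:density}

We use the greedy partition of \cite{GLMWZ16,GPW20}, with clauses in the role of
coordinates. Only Alice's set needs to be partitioned.

\begin{lemma}\label{lm:partition}
Every $A\subseteq\ZO^X$ can be partitioned into a remainder $A_0$ with
$\Pr[A_0]<q^{D/4}$ and some further parts. Each further part $A'$ has an
associated set $T\subseteq I$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{p:size} $|T|\le D/2$ and $\Pr[A']\ge q^{D/2}$;
\item\label{p:fixed} for each $i\in T$, on $A'$ we have $g_i=1$ and $a_i$ equals
a constant $\pi_i$;
\item\label{p:spread} $\Pr[g_S=1\mid A']\le(2\sqrt q)^{|S|}$ for all
$S\subseteq I\setminus T$ with $|S|\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $T\subseteq I$ and $\pi\in\mathbb R^T$, let $E_{T,\pi}$ be the event that
$g_i=1$ and $a_i=\pi_i$ for all $i\in T$. Let $A^*$ be the part of $A$ that is
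not yet covered. If $\Pr[A^*]<q^{D/4}$, set $A_0=A^*$ and stop. Otherwise
consider the pairs $(T,\pi)$ with
\[
|T|\le r\qquad\text{and}\qquad\Pr[E_{T,\pi}\mid A^*]\ge q^{|T|/2}.
\]
The empty set qualifies. Choose a pair with $|T|$ largest, make
$A'=A^*\cap E_{T,\pi}$ a part, and repeat.

Property \ref{p:fixed} holds by construction. By
Lemma~\ref{lm:indep}\ref{i:gate},
\[
q^{|T|/2}q^{D/4}\le\Pr[A']\le\Exp[g_T]\le q^{|T|},
\]
which gives \ref{p:size}. For \ref{p:spread}, let $S$ be nonempty, and note that
$|T\cup S|\le r$. Each $a_i$ takes two values, so $\pi$ has $2^{|S|}$ possible
extensions $\pi'$ to $T\cup S$. By the choice of $T$, each of them has
$\Pr[E_{T\cup S,\pi'}\mid A^*]<q^{(|T|+|S|)/2}$. Sum over $\pi'$ and divide by
$\Pr[A'\mid A^*]\ge q^{|T|/2}$.
\end{proof}

Property \ref{p:spread} improves the level-$k$ inequality by a factor that is
exponential in $\Delta k$. This is the reason for splitting Alice's variables
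into $P$ and $Q$.

\begin{lemma}\label{lm:gain}
Let $A'$ and $T$ be as in Lemma~\ref{lm:partition}. Let $1\le k\le D$, and let
$t\ge2$ be even with $tk\le r$. Then
\[
\sum_{S\subseteq I\setminus T,\ |S|=k}\Exp[\one_{A'}g_Sa_S]^2
\le(2\sqrt q\,t)^k\Pr[A']^{2-2/t}.
\]
\end{lemma}

\begin{proof}
Write $x=(u,z)\in\ZO^P\times\ZO^Q$, and define
\[
p(z)=\Pr_u[(u,z)\in A'],\qquad c_S(z)=\Exp_u[\one_{A'}(u,z)\,a_S(u)].
\]
Below, any $z$ with $p(z)=0$ contributes zero. By Cauchy--Schwarz and property
\ref{p:spread},
\[
\Exp[\one_{A'}g_Sa_S]^2=\Exp_z[g_Sc_S]^2
\le\Exp_z[g_S\,p]\cdot\Exp_z[c_S^2/p]
\le(2\sqrt q)^k\Pr[A']\cdot\Exp_z[c_S^2/p].
\]
For each fixed $z$, Lemma~\ref{lm:level} gives
$\sum_Sc_S(z)^2\le t^kp(z)^{2-2/t}$. By concavity,
\[
\sum_S\Exp_z[c_S^2/p]\le t^k\Exp_z[p^{1-2/t}]\le t^k\Pr[A']^{1-2/t}.\qedhere
\]
\end{proof}

\subsection{Upper bound on arbitrary rectangles}\label{sec:arbitrary}

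\begin{lemma}\label{lm:dominate}
Let $K=\exp(4q^{1/8}r)$. Every rectangle $R$ satisfies
$|\Exp[\mu\one_R]|\le K\Pr[R]+q^{D/8}$.
\end{lemma}

\begin{proof}
Let $R=A\times B$. If $\Pr[B]<q^{D/4}$, the claim follows from
Lemma~\ref{lm:spectral}, so assume otherwise. Partition $A$ by
Lemma~\ref{lm:partition}. By Lemma~\ref{lm:spectral}, the rectangle
$A_0\times B$ contributes at most $q^{D/8}$. It remains to prove, for each other
part $A'$, that
\begin{equation}\label{eq:part}
|\Exp[\mu\one_{A'\times B}]|\le K\rho,\qquad\text{where }\rho=\Pr[A'\times B].
\end{equation}
Note that $\rho\ge q^{D/2}q^{D/4}\ge q^D$.

Let $T$ and $\pi$ be associated with $A'$. For $i\in T$ we have $h_i=\pi_ib_i$
on $A'\times B$. So on this rectangle
\[
\mu=\sum_{k=0}^D(-1)^kw_k\sum_{S\subseteq I\setminus T,\ |S|=k}h_S,
\qquad\text{where }
w_k(y)=\sum_{S'\subseteq T,\ |S'|\le D-k}(-1)^{|S'|}\pi_{S'}b_{S'}(y).
\]
Each product $\pi_ib_i$ lies in $[-q,1]$. If $k\le D-|T|$, then
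$w_k=\prod_{i\in T}(1-\pi_ib_i)$ lies in $[0,e^{qD}]$. Otherwise
$k>D/2\ge|T|$, and $|w_k|\le2^{|T|}\le2^k$. In both cases
\begin{equation}\label{eq:wk}
|w_k|\le e^{qD}2^k.
\end{equation}

The contribution of level $k$ to \eqref{eq:part} is, up to sign,
\[
L_k=\sum_{S\subseteq I\setminus T,\ |S|=k}
\Exp[\one_{A'}g_Sa_S]\cdot\Exp[\one_Bw_kb_S].
\]
By \eqref{eq:wk}, $|L_0|\le e^{qD}\rho$. For $1\le k\le D$, let $t$ be the
largest even integer that is at most $r/k$. Then $t\ge r/(2k)\ge8D/k$, and so
$\rho^{-1/t}\le q^{-k/8}$. Lemma~\ref{lm:level} and \eqref{eq:wk} give
\[
\sum_{S}\Exp[\one_Bw_kb_S]^2\le(e^{qD}2^k)^2\,t^k\Pr[B]^{2-2/t}.
\]
Combining this with Lemma~\ref{lm:gain} by Cauchy--Schwarz, we get
\[
|L_k|\le e^{qD}\bigl(2\sqrt2\,q^{1/4}t\bigr)^k\rho^{1-1/t}
\le e^{qD}\Bigl(\frac{3q^{1/8}r}{k}\Bigr)^k\rho
\le e^{qD}\,\frac{(3q^{1/8}r)^k}{k!}\,\rho.
\]
The sum over $k\ge0$ is at most $\exp(qD+3q^{1/8}r)\rho\le K\rho$.
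\end{proof}

\subsection{Proof of Theorem~\ref{th:witness}}\label{sec:final}

\begin{proof}
Put $\gamma=\kappa/32000$ and $\delta=\gamma/1000$. If $r<16000$, then
$\Delta>\kappa n/16000\ge\delta n$. Since $\Pr[F_i]=2^{-\Delta}$, the choice
$\nu=W=1$ works. So assume $r\ge16000$, as in the preceding sections.

Let $D'=\lfloor D/1000\rfloor=\lfloor\kappa n/(16000\Delta)\rfloor\ge1$. Then
$\Delta D'\ge\gamma n$. Let $\mathcal J$ be the family of all subsets of $J$ of
size at most $D'$, and define
\[
\sigma=\sum_{S\in\mathcal J}(-1)^{|S|}h_S,\qquad
\nu=\mu\sigma,\qquad
W=K\sum_{S\in\mathcal J}|h_S|.
\]
We record three estimates. First, $q^{1/8}=2^{-\Delta/128}$ and $r\le n$, so
\begin{equation}\label{eq:K}
K\le\exp(4\cdot2^{-\Delta/128}n)\le2^{\gamma n/500}\le2^{\Delta D'/500}.
\end{equation}
Second, the code of an irregular clause has at least $2^{0.999\Delta}$ elements.
By \eqref{eq:moments} and the goodness of the partition,
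\begin{equation}\label{eq:omega}
\omega:=\sum_{i\in J}\Exp|h_i|
\le6\cdot2^{0.99\Delta}n\cdot2\cdot2^{-0.999\Delta}\le2^{-\Delta/200}n.
\end{equation}
Third, $n/D'\le\Delta/\gamma$ gives
$|\mathcal J|\le(e\,2^{1.01\Delta}n/D')^{D'}\le2^{2\Delta D'}$. Also
$q^{D/8}=2^{-\Delta D/128}\le2^{-7\Delta D'}$. Hence
\begin{equation}\label{eq:count}
|\mathcal J|\,2^{\Delta D'}q^{D/8}\le2^{-4\Delta D'}\le2^{-\delta n}.
\end{equation}

\paragraph{Property \ref{w1}.}
Expanding $\mu\sigma$ gives the constant $1$ plus terms $\pm h_S$ with
$1\le|S|\le D+D'\le r$. These terms have mean zero by
Lemma~\ref{lm:indep}\ref{i:mean}.

\paragraph{Property \ref{w3}.}
Let $R$ be a rectangle and let $S\in\mathcal J$. Splitting $R$ according to the
assignment to $N(S)$ gives at most $2^{\Delta D'}$ rectangles. On each of them
$h_S$ is a constant in $[-1,1]$. Apply Lemma~\ref{lm:dominate} to each piece and
use \eqref{eq:count}. For every subfamily $\mathcal S\subseteq\mathcal J$ we
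obtain
\begin{equation}\label{eq:family}
\sum_{S\in\mathcal S}|\Exp[\mu h_S\one_R]|
\le K\sum_{S\in\mathcal S}\Exp[|h_S|\one_R]+2^{-4\Delta D'}.
\end{equation}
Taking $\mathcal S=\mathcal J$ proves \ref{w3}.

\paragraph{Property \ref{w2}.}
Let $R\subseteq F_i$. If $i\in I$, split $R$ in the same way. Every piece lies
in $F_i$, so Lemma~\ref{lm:spectral} and \eqref{eq:count} give
$|\Exp[\nu\one_R]|\le|\mathcal J|\,2^{\Delta D'}q^D\le2^{-\delta n}$.

If $i\in J$, then by Fact~\ref{fc:cancel} only sets of size exactly $D'$ survive
in $\sigma$ on $R$. By \eqref{eq:family} and the $r$-wise independence of
$(h_j)_{j\in J}$,
\[
|\Exp[\nu\one_R]|
\le K\sum_{S\subseteq J,\ |S|=D'}\ \prod_{j\in S}\Exp|h_j|+2^{-4\Delta D'}
\le K\Bigl(\frac{e\omega}{D'}\Bigr)^{D'}+2^{-4\Delta D'}.
\]
By \eqref{eq:omega},
$e\omega/D'\le e\Delta2^{-\Delta/200}/\gamma\le2^{-\Delta/250}$. Together with
\eqref{eq:K}, this bounds the last expression by
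$2\cdot2^{-\Delta D'/500}\le2\cdot2^{-\gamma n/500}\le2^{-\delta n}$.

\paragraph{Property \ref{w4}.}
For $S,S'\in\mathcal J$ we have $|S\cup S'|\le r$, so $\Exp|h_Sh_{S'}|$ factors
over the indices. Dropping the restriction on the sizes only adds nonnegative
products. Therefore
\[
\Exp[W^2]\le K^2\prod_{i\in J}\bigl(1+2\Exp|h_i|+\Exp[h_i^2]\bigr)
\le K^2e^{3\omega}
\le\exp\bigl(8\cdot2^{-\Delta/128}n+3\cdot2^{-\Delta/200}n\bigr).
\]
This is at most $\exp(2^{-\Delta/250}n)\le\exp(2^{-\delta\Delta}n)$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lm:random}}\label{app:random}

\paragraph{Expansion.}
Choose $\kappa$ so that $(2\kappa)^{\eta/2}\le1/128$. Fix a set $S$ of $s$ clause
indices, where $1\le s\le\kappa n/\Delta$, and put $u=s\Delta/n\le\kappa$. Reveal
the $s\Delta$ variable occurrences of these clauses one at a time. Each is
uniform over at least $n-\Delta\ge n/2$ variables. So, conditioned on the past,
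it repeats an earlier variable with probability at most $2u$.

If $|N(S)|<(1-\eta)\Delta s$, then there are more than $\eta\Delta s$ repeats.
This has probability at most $2^{\Delta s}(2u)^{\eta\Delta s}$. The number of
choices for $S$ is at most $(em/s)^s\le(e\Delta4^\Delta/u)^s$. Using
$\eta\Delta\ge4$ and $4e\Delta\le8^\Delta$, the probability that some set of size
$s$ fails to expand is at most
\[
\Bigl(\frac{e\Delta8^\Delta}{u}(2u)^{\eta\Delta}\Bigr)^s
\le\Bigl(4e\Delta8^\Delta u\,(2\kappa)^{\eta\Delta/2}\Bigr)^s
\le(2^{-\Delta}u)^s\le\frac{s\Delta}{n}\,2^{-s\Delta}.
\]
The sum over $s$ is at most $\frac1n\sum_{j\ge1}j2^{-j}=2/n$.

\paragraph{Partitions.}
Fix $[n]=P\sqcup Q\sqcup Y$ with all three parts of size at least $n/7$. The
number of variables that a random clause has in a given part is hypergeometric
with mean at least $\Delta/7$. By the Chernoff bound, which also holds for
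sampling without replacement, it is below $\Delta/14$ with probability at most
$e^{-\Delta/56}$. So a clause is irregular with probability at most
$3e^{-\Delta/56}\le2^{-\Delta/50}$.

The number of irregular clauses is therefore binomial with mean at most
$M=2^{0.99\Delta}n$. It exceeds $6M$ with probability at most
$2^{-6M}\le2^{-6n}$. Take a union bound over the at most $3^n$ choices of
$(P,Q,Y)$. Finally, every balanced partition gives such a triple when $X$ is
split as evenly as possible. \qed

\section{Proof of Lemma~\ref{lm:level}}\label{app:level}

Put $c_S=\Exp[f\xi_S]$ and $Z(\xi)=\sum_{|S|=k}c_S\xi_S$. Every monomial of
$Z^t$ involves at most $tk\le r$ variables, and $t$ is even. Hence
$\|Z(\xi)\|_t=\|Z(\xi')\|_t$, where the $\xi'_i$ are fully independent and have
the same marginals as the $\xi_i$.

Given $\xi'$, draw independent signs $s_i\in\{\pm1\}$ with
$\Exp[s_i\mid\xi']=\xi'_i$. Unconditionally, these signs are independent and
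uniform. By multilinearity, $Z(\xi')=\Exp[Z(s)\mid\xi']$.

Bonami's inequality \cite[Chapter~9]{OD14} states that a polynomial $Z$ of
degree at most $k$ in independent uniform signs satisfies
$\|Z\|_t\le(t-1)^{k/2}\|Z\|_2$ for $t\ge2$. Together with Jensen's inequality it
gives $\|Z(\xi)\|_t\le t^{k/2}\|c\|_2$. By H\"older's inequality,
\[
\|c\|_2^2=\Exp[fZ(\xi)]\le\Pr[E]^{1-1/t}\,t^{k/2}\|c\|_2,
\]
and the lemma follows. \qed

\section{Proof of Lemma~\ref{lm:triangles}}\label{app:triangles}

Write $\|B\|$ for the operator norm of a matrix $B$. Write $\|B\|_{S_p}$ for its
Schatten norm, which is the $\ell_p$ norm of its singular values. We use two
classical theorems.
\begin{itemize}
\item \emph{Grothendieck factorization} (see \cite{Pis12}). Let $G$ be a real
matrix with $|f^{\mathsf T}Gg|\le b$ for all vectors $f,g$ with entries in
$[-1,1]$. Then $G=\operatorname{diag}(\alpha)\,B\operatorname{diag}(\alpha')$
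for some Euclidean unit vectors $\alpha,\alpha'$ and some matrix $B$ with
$\|B\|\le2b$.
\item \emph{Macaev's theorem} (see \cite[Chapter~III]{GK70}). For $1<p<\infty$
there is a constant $M_p\ge1$, independent of the dimension, such that the
strictly upper triangular part of any square matrix $B$ has Schatten $p$-norm at
most $M_p\|B\|_{S_p}$.
\end{itemize}

Let $\Theta=\{(x,y):u(x)\ge v(y)\}$ be a triangle, and let $\circ$ denote the
entrywise product. We claim that $\|B\circ\one_\Theta\|_{S_p}\le M_p\|B\|_{S_p}$
for every matrix $B$. List the rows and columns of $B$ together, in decreasing
order of their values $u(x)$ and $v(y)$, with rows first in case of a tie. Then
$x$ precedes $y$ exactly when $(x,y)\in\Theta$. Pad $B$ with zeros to a square
matrix indexed by this list. Padding does not change Schatten norms, and the
strictly upper triangular part of the padded matrix is the padded
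$B\circ\one_\Theta$. So the claim follows from Macaev's theorem.

Now let $G$ be as in the lemma. A pair of sign vectors splits $G$ into four
rectangles, so the factorization applies with $b=4\beta$ and gives
$\|B\|\le8\beta$. Since $B$ has rank at most $2^n$, we have
$\|B\|_{S_p}\le2^{n/p}\cdot8\beta$. If $\Lambda$ is an intersection of at most
$d$ triangles, applying the claim once for each triangle yields
\[
\Bigl|\sum_{(x,y)\in\Lambda}G(x,y)\Bigr|
=|\alpha^{\mathsf T}(B\circ\one_\Lambda)\alpha'|
\le\|B\circ\one_\Lambda\|_{S_p}
\le8M_p^d\,2^{n/p}\beta.
\]
\qed

\end{document}
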